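\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}

\title[The Proportion of Simple Closed Geodesics]{The Proportion of Simple
Closed Geodesics on Hyperbolic Surfaces of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a Weil--Petersson random hyperbolic surface of large genus $g$, most
closed geodesics much shorter than $\sqrt g$ are simple, and most of those
much longer are not. We determine the proportion of simple geodesics
through this transition and beyond it. With high probability, for lengths
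up to $L=o(g)$ the proportion is $\exp\{-(1+o(1))L^2/(4\pi^2g)+o(1)\}$.
The number of self-intersections is asymptotically Poisson when $L$ is of
order $\sqrt g$, and its lower tail has the Poisson large deviation rate
whenever $\sqrt g\ll L\ll g$. The same laws hold on every surface with a
spectral gap and not too many short geodesics, including an explicit family
of arithmetic surfaces.
\end{abstract}

\maketitle

\section{How Often is a Closed Geodesic Simple?}\label{sec:intro}

List the primitive oriented closed geodesics of length at most $L$ on a
closed oriented hyperbolic surface $X$ of genus $g$, and draw one of them,
$\gamma$, uniformly. Write $\ell(\gamma)$ for its length and
$\iota(\gamma)$ for its number of self-intersections.\footnote{That is, the
number of unordered pairs of distinct times, modulo the period, at which
$\gamma$ occupies the same point.} When $X$ is fixed and $L\to\infty$, the
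count $\iota(\gamma)$ is with high probability asymptotic to
\begin{equation}\label{eq:mu}
  \mu(L)=\frac{L^2}{4\pi^2(g-1)};
\end{equation}
see \cite{lalley96}. In this limit, by theorems of Huber \cite{huber} and
Mirzakhani \cite{mirz08}, the chance that $\gamma$ is simple is of order
$L^{6g-5}e^{-L}$. These results do not address lengths that are small
compared with the genus. For such lengths Lipnowski and Wright \cite{LW}
conjectured, and Wu and Xue \cite[Theorem 4]{WX} proved, that on a
Weil--Petersson random surface the chance tends to $1$ if $L\ll\sqrt g$ and
to $0$ if $L\gg\sqrt g$. Dozier and Sapir \cite{DS} treated the question
as a birthday problem, and showed on expander surfaces that most geodesics
much longer than $\sqrt g\log g$ are not simple.

What remains is to find the proportion itself once it has left $1$, and
thereby to count the simple closed geodesics longer than $\sqrt g$ on a
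typical surface. The birthday analogy suggests the answer $e^{-\mu(L)}$.
The predictions of Saad, Shenker and Stanford \cite{SSS} for
Weil--Petersson volumes with long boundary suggest the same factor for the
\emph{mean} count. A mean, however, bounds the typical count only from
above, and the event in question has exponentially small probability on
each surface. We prove that the birthday answer is correct, from both sides
and on individual surfaces, up to every length $L=o(g)$.

\begin{definition}
For $0\le q\le1$ let $N_q(L)=\sum q^{\iota(\gamma)}$, summed over the
primitive oriented closed geodesics with $\ell(\gamma)\le L$. With
$0^0=1$, the number $N_0(L)$ counts the simple ones, and $N(L):=N_1(L)$
counts all of them.
\end{definition}

\begin{theorem}\label{thm:random}
There are constants $C,\varepsilon_0>0$ such that, with Weil--Petersson
probability tending to $1$ as $g\to\infty$, a surface of genus $g$
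satisfies
\begin{equation}\label{eq:main}
  \Big|\log\frac{N_q(L)}{N(L)}+(1-q)\mu(L)\Big|
  \le C\Big(\frac Lg\Big)^{1/25}\big(1+\mu(L)\big)
\end{equation}
for all $g^{1/4}\le L\le\varepsilon_0g$ and all $0\le q\le1$.
\end{theorem}

Randomness of the surface is needed only to verify the hypotheses of a
deterministic statement. Let $\lambda_1(X)$ be the first positive
eigenvalue of the Laplacian.

\begin{theorem}\label{thm:det}
For each $\delta>0$ there are $D,C,g_0,\varepsilon_0>0$ with the following
property. Suppose that $X$ has genus $g\ge g_0$, that
$\lambda_1(X)\ge\delta$, and that its primitive oriented closed geodesics
satisfy
\begin{equation}\label{eq:short}
  \sum_{\ell(\gamma)\le D\log g}
  \frac{\ell(\gamma)}{\sinh^2(\ell(\gamma)/2)}\le g^{1/4}.
\end{equation}
Then \eqref{eq:main} holds for all $g^{1/4}\le L\le\varepsilon_0g$ and
$0\le q\le1$.
\end{theorem}

\begin{corollary}\label{cor:laws}
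Consider surfaces of genus $g\to\infty$ for which \eqref{eq:main} holds
with fixed constants, and let $\gamma$ be drawn as above, with $L=L(g)$.
\begin{enumerate}
\item[(a)] If $L/\sqrt g\to b\in(0,\infty)$, then $\iota(\gamma)$ converges
in law to the Poisson distribution of mean $b^2/(4\pi^2)$.
\item[(b)] If $L/\sqrt g\to\infty$ and $L/g\to0$, then for each
$a\in[0,1]$,
\[
  \log\PP\{\iota(\gamma)\le a\mu(L)\}=-(1-a+a\log a+o(1))\,\mu(L).
\]
In particular, $N_0(L)=N(L)\exp\{-(1+o(1))L^2/(4\pi^2g)\}$.
\end{enumerate}
\end{corollary}

The scale $g$ is the natural limit of this law. Since $N(L)\le Cge^L$, at
$L=5\pi^2g$ it would predict fewer than one simple geodesic. We do not
determine the exact exponential rate when $L/g$ tends to a positive
constant; for small constants \eqref{eq:main} gives it up to a small
relative error.

Section~\ref{sec:kernel} contains the estimates for the geodesic flow. The
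expression of a self-intersection count as a sum over pairs of segments,
with a kernel whose row integrals are constant, is due to Lalley
\cite[Section 2]{lalley09}. In Section~\ref{sec:chains} closed geodesics
are replaced by closed paths of a Markov chain.
Theorem~\ref{thm:det} is proved in Section~\ref{sec:insert}, by an
induction of the type used for the local lemma of Erd\H os and Lov\'asz
\cite{EL}. Section~\ref{sec:appl} deduces Theorem~\ref{thm:random} and
Corollary~\ref{cor:laws}, and gives arithmetic examples.

\section{The Intersection Kernel and Mixing}\label{sec:kernel}

\subsection{Conventions}
Until the end of Section~\ref{sec:insert}, the surface
$X=\Gamma\backslash\HH$ satisfies the hypotheses of
Theorem~\ref{thm:det}. Positive constants $C,c$, and those implied by
$O(\cdot)$, depend only on $\delta$. We take $\varepsilon_0$ small and
$g_0$ large in terms of them. Fix $L$ and $q$, and for $T\in[L/2,2L]$ put
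\[
  \varepsilon=L/g,\qquad \rho=\varepsilon^2,\qquad
  n=\lceil L\varepsilon^{1/20}\rceil,\qquad t=T/n,\qquad
  J=\lceil\log g\rceil .
\]
Then $\mu(L)$ is comparable to $L\varepsilon$, and
\begin{equation}\label{eq:sizes}
  g^{-3/4}\le\varepsilon\le\varepsilon_0,\qquad
  \tfrac14\varepsilon^{-1/20}\le t\le2\varepsilon^{-1/20}\le2g^{3/80},
  \qquad n\ge g^{17/80}.
\end{equation}

Let $G=\mathrm{PSL}_2(\mathbb R)$, with a fixed Haar measure and
left-invariant metric, and let $o$ be the point $\sqrt{-1}$ of $\HH$. The
unit tangent bundle is $\Omega=\Gamma\backslash G$, the base point of
$x\in\Omega$ is $xo$, and $\tilde x\in G$ denotes a lift of $x$. The
geodesic flow is $x\mapsto xa_s$, where
$a_s=\mathrm{diag}(e^{s/2},e^{-s/2})$, and $x\mapsto xr_\theta$ rotates a
vector through the angle $\theta$. Norms and inner products refer to
$L^2(\nu)$, where $\nu$ is the Liouville probability measure. Put
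$U_sf(x)=f(xa_s)$ and $\Pi f=\int f\,d\nu$.

We use exponential mixing in the following form \cite{ratner,matheus}. If
$\lambda_1(X)\ge\delta$, then
\begin{equation}\label{eq:mixing}
  |\ip{f}{U_sf'}-\Pi f\,\Pi f'|\le Ce^{-c_0|s|}\nm{f}_*\nm{f'}_*,
  \qquad \nm{f}_*:=\sum_{k=0}^3\nm{\partial_\theta^kf},
\end{equation}
where $\partial_\theta$ generates the rotations and $C,c_0>0$ depend only
on $\delta$. We set $D=4/c_0$.

By \eqref{eq:short} the systole of $X$ is at least $cg^{-1/4}$. Comparison
of areas then shows that a unit ball in $\HH$ contains at most $Cg^{1/2}$
points of any $\Gamma$-orbit, and that $X$ can be partitioned into at most
$Cg^{3/2}$ sets of diameter at most $1$.

\subsection{The kernel}
Let $\alpha(x)$ be the geodesic segment $s\mapsto xa_so$, $0\le s\le t$.

\begin{definition}
$H(x,y)$ is the number of pairs of times at which $\alpha(x)$ and
$\alpha(y)$ meet transversally. The pair $(x,y)$ is \emph{marginal} if an
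endpoint of one segment is within distance $\varepsilon$ of the other
segment.
\end{definition}

Let $\mathbf h=a_sr_\theta a_{-s'}$ be the random element of $G$ in which
$s,s',\theta$ are independent, $s$ and $s'$ are uniform on $[0,t]$, and
$\theta$ has density $|\sin\theta|/4$ on $[0,2\pi)$. Put
\[
  p=\frac{t^2}{2\pi^2(g-1)},\qquad\text{so that}\qquad
  \tfrac12n^2p=\mu(T),\quad np\le C\varepsilon t .
\]

\begin{lemma}\label{lem:crofton}
For every $x\in\Omega$ and every measurable $\Phi\ge0$,
\begin{equation}\label{eq:crofton}
  \int\Phi(y)H(x,y)\,d\nu(y)=p\,\EE\,\Phi(x\mathbf h).
\end{equation}
Moreover, $\nu\{y:(x,y)\text{ is marginal}\}\le C\varepsilon t/g$.
\end{lemma}

\begin{proof}
The map $(s,\theta,s')\mapsto xa_sr_\theta a_{-s'}$, restricted to
$\sin\theta\ne0$, takes the value $y$ exactly $H(x,y)$ times. It pulls
$\nu$ back to $|\sin\theta|\,ds\,d\theta\,ds'/(2\pi\,\mathrm{area}(X))$.
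Since $\mathrm{area}(X)=4\pi(g-1)$, this gives \eqref{eq:crofton}.

The $\varepsilon$-neighborhood of $\alpha(x)$ has area $O(\varepsilon t)$,
which accounts for the endpoints of $\alpha(y)$. If $\alpha(y)$ passes
within $\varepsilon$ of a given point, then one of $O(t/\varepsilon)$
equally spaced points on it lies in a given ball of radius $2\varepsilon$.
This too has probability $O(\varepsilon t/g)$.
\end{proof}

\subsection{Loops}
The next estimate will let us disregard crossings between parts of a
geodesic that are close in time.

\begin{lemma}\label{lem:loops}
For every $h\in G$,
\[
  \nu\{x: d(\eta\tilde xo,\tilde xho)\le3
  \text{ for some }\eta\in\Gamma\setminus\{1\}\}\le Cg^{-3/4}.
\]
\end{lemma}

\begin{proof}
Let $r=d(o,ho)$ and $R=r+3$. Suppose first that $R\le D\log g$. Given
$z=\tilde xo$, the point $\tilde xho$ is uniform on the circle of radius
$r$ about $z$. A ball of radius $3$ contains a fraction $O(e^{-r})$ of this
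circle. The measure in question is therefore at most
\begin{equation}\label{eq:orbitcount}
  \frac{Ce^{-r}}{g}\int_X\#\{\eta\ne1:d(z,\eta z)\le R\}\,dz .
\end{equation}
Unfold the integral by conjugacy classes. The $k$th power of a primitive
class of length $\ell$, with $k\ell\le R$, contributes the area
$2\ell\sinh w$ of a collar, where $\cosh w=\sinh(R/2)/\sinh(k\ell/2)$. This
is at most
\[
  2\ell\cosh^2w\le\frac{e^R\,\ell}{k^2\sinh^2(\ell/2)} .
\]
By \eqref{eq:short} the integral is at most $Ce^Rg^{1/4}$, as required.

If $R>D\log g$, partition $X$ into $O(g^{3/2})$ sets $B$ of diameter at
most $1$, and let $B'$ be the $3$-neighborhood of $B$, which has area
$O(1)$. Regard their indicators as rotation-invariant functions on
$\Omega$, and write $h=r_\theta a_rr_{\theta'}$. By \eqref{eq:mixing} the
measure is at most
$\sum_B\ip{1_B}{U_r1_{B'}}\le C/g+Cg^{3/2}e^{-c_0r}\le C/g$.
\end{proof}

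\subsection{The smoothed flow with obstacles}
Choose a smooth probability density $\chi$ on $G$ that is invariant under
inversion and supported within $\rho$ of the identity. We may assume that
$\chi\le C\rho^{-3}$ and that its derivatives of order $k\le3$ have $L^1$
norm at most $C\rho^{-k}$. The operator
$Sf(x)=\int f(x\xi)\chi(\xi)\,d\xi$ is Markov and self-adjoint. Its kernel
$K$ with respect to $\nu$ satisfies
$K\le Cg\cdot\rho^{-3}\cdot g^{1/2}\le g^7$. By \eqref{eq:mixing},
\begin{equation}\label{eq:gap}
  \nm{SU_sS-\Pi}\le\min(1,C\rho^{-6}e^{-c_0|s|}).
\end{equation}
For $F:\Omega\to[0,1]$ define
\[
  Q[F]f=S(F\cdot U_tSf),\qquad P=Q[1].
\]
These are positivity-preserving contractions, and $\ip{1}{Q[F]1}=\Pi F$.
By \eqref{eq:sizes} and \eqref{eq:gap} we have
$\nm{P-\Pi}\le\varepsilon$.

Call $F:\Omega\to[0,1]$ an \emph{obstacle function} if there is a union
$A$ of at most $n$ segments of length $t$ such that $F(x)=0$ unless
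$\alpha(x)$ comes within distance $1$ of $A$.

\begin{lemma}\label{lem:obstacle}
There is a constant $C_1\ge1$ such that, with
$\sigma=C_1\sqrt\varepsilon\log(1/\varepsilon)$, every obstacle function
satisfies
\[
  \Pi F\le C\varepsilon t,\qquad
  \nm{Q[F]1}\le\sigma,\qquad \nm{Q[F]^*1}\le\sigma,\qquad
  \nm{Q[F]}\le2\sqrt\sigma+\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $b$ be the indicator of the vectors based within distance $3$ of $A$.
Since $nt\le2L$, we have $\Pi b=\nm b^2\le C\varepsilon$. If $F(x)>0$, then
$xa_so$ is within $2$ of $A$ for some integer $s\in[0,t]$, and then
$Sb(xa_s)=1$. Hence $F\le\sum_sU_sSb$, which gives the first bound. By
\eqref{eq:gap},
\[
  \nm{Q[F]1}=\nm{SF}\le\sum_s\nm{SU_sSb}
  \le C\varepsilon t+C\sqrt\varepsilon\log(1/\varepsilon)\le\sigma .
\]
The same computation applies to $Q[F]^*1=SU_{-t}F$.

Finally let $f,f'\ge0$ have norm $1$, and split $f=f_1+f_2$, where $f_2$ is
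the restriction of $f$ to $\{f>\sigma^{-1/2}\}$. Then
$\Pi f_2\le\sqrt\sigma$, so
\[
  \ip{f}{Q[F]f'}\le\sigma^{-1/2}\ip{Q[F]^*1}{f'}+\ip{f_2}{Pf'}
  \le2\sqrt\sigma+\varepsilon . \qedhere
\]
\end{proof}

\section{Closed Chains and Closed Geodesics}\label{sec:chains}

\subsection{The chain}
Consider the Markov chain
\begin{equation}\label{eq:chain}
  x_{i+1}=x_ia_t\xi_i ,
\end{equation}
where the $\xi_i$ are independent with density $\chi*\chi$. In the
\emph{stationary chain} each $x_i$ has law $\nu$ and is independent of the
whole sequence $(\xi_k)$. The $m$-step transition density with respect to
$\nu$ is
\begin{equation}\label{eq:density}
  \ip{K(xa_t,\cdot)}{P^{m-1}K(\cdot,y)}
  =1+O(g^7\varepsilon^{m-1})=1+O(g^{-3})\qquad(m\ge J).
\end{equation}

A \emph{cycle} is a family $(x_i,\xi_i)_{i\in\mathbb Z/n}$ satisfying
\eqref{eq:chain}. Let $M=M_T$ be the measure on cycles that integrates the
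$x_i$ against Haar measure on $\Omega$ and sums over the admissible $\xi_i$
with weight $\prod_i(\chi*\chi)(\xi_i)$. Its projection to the $x_i$ has
as its $\nu^n$-density the cyclic product of the one-step transition
densities. Thus, given the variables outside an interval of indices, those
inside form a bridge of the chain. By \eqref{eq:density} the total mass of
$M$ is $1+O(g^{-3})$.

A lift of one $x_i$ determines lifts of all its successors and
predecessors through \eqref{eq:chain}, and hence lifted segments
$\tilde\alpha_k\subset\HH$. After $n$ steps the lift has been moved by an
element of $\Gamma$. Its conjugacy class is the \emph{class} of the cycle.

\subsection{Shadowing and counting}

\begin{lemma}\label{lem:shadow}
Let $\xi_1,\dots,\xi_n$ be within $2\rho$ of the identity. There are
$u_i=1+O(\rho)$ in $G$ and $\tau_i=t+O(\rho)$ such that
\begin{equation}\label{eq:shadow}
  u_ia_{\tau_i}=a_t\xi_iu_{i+1}\qquad(i\in\mathbb Z/n).
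\end{equation}
The product $a_t\xi_1\cdots a_t\xi_n$ is hyperbolic, with translation
length $\ell=\sum\tau_i$. For fixed $\xi_i$ we have $d\ell/dT=1+O(\rho)$.
\end{lemma}

\begin{proof}
In the visual metric from $o$, each $\xi_i$ moves points of $\partial\HH$
by $O(\rho)$. Since $t$ is large, each $a_t\xi_i$ maps a suitable arc of
radius $C\rho$ about $\infty$ into itself, and each inverse does the same
for an arc about $0$. The product has a fixed point in each arc.
Transporting these two points by the factors gives a pair of points for
each $i$, one in each arc, with $a_t\xi_i$ carrying pair $i+1$ to pair $i$.
Choose $u_i=1+O(\rho)$ sending $(0,\infty)$ to pair $i$. Then
$u_i^{-1}a_t\xi_iu_{i+1}$ is diagonal, and its upper left entry is
$e^{t/2}(1+O(\rho))$. This proves \eqref{eq:shadow}, and shows that the
cyclic product starting at $i$ equals $u_ia_\ell u_i^{-1}$.

If the $i$th factor $a_t$ alone is replaced by $a_{t+s}$, the trace becomes
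$\operatorname{tr}(u_i^{-1}a_su_ia_\ell)$. Its derivative at $s=0$ is
$(1+O(\rho))\sinh(\ell/2)$. As the trace equals $2\cosh(\ell/2)$, the
corresponding derivative of $\ell$ is $1+O(\rho)$. Sum over $i$ and recall
that $t=T/n$.
\end{proof}

Thus the vectors $x_iu_i$ lie in order on the closed geodesic representing
the class of the cycle. They cut it into pieces $\gamma_i$, whose lifted
endpoints are within $O(\rho)$ of those of $\tilde\alpha_i$. By convexity
of the distance function, the whole piece is then within $O(\rho)$ of
$\tilde\alpha_i$. Also
\begin{equation}\label{eq:Delta}
  |\ell-T|\le\Delta:=Cn\rho,\qquad\text{and}\qquad
  \Delta=O(L\varepsilon^2)=O(\varepsilon\mu(L)).
\end{equation}

After averaging over $T$, all primitive classes receive nearly the same
mass. Put $\omega(T)=\sinh^2(T/2)/T$.

\begin{lemma}\label{lem:mass}
There is an absolute constant $c_*>0$ with the following property. For
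$[T_0,T_1]\subset[L/2,2L]$ and a conjugacy class $\gamma$ of length $\ell$,
let
\[
  m(\gamma)=c_*\int_{T_0}^{T_1}\omega(T)\,
  M_T\{\text{cycles of class }\gamma\}\,dT .
\]
Then $m(\gamma)\le e^{C\Delta}$, and $m(\gamma)=0$ unless
$\ell\in[T_0-\Delta,T_1+\Delta]$. If $\gamma$ is primitive and
$\ell\in[T_0+\Delta,T_1-\Delta]$, then $m(\gamma)\ge e^{-C\Delta}$.
\end{lemma}

\begin{proof}
Let $f_T$ be the density on $G$ of $a_t\xi_1\cdots a_t\xi_n$, with
independent $\xi_i$. It is smooth, with compact support in the set of
hyperbolic elements. Unfolding the variables $x_2,\dots,x_n$, and then the
conjugacy class, gives
\[
  M_T\{\text{class }\gamma\}
  =\int_{\Gamma\backslash G}\sum_{\eta\in\gamma}f_T(x^{-1}\eta x)\,dx
  =\ell_0\int_{\{a_s\}\backslash G}f_T(x^{-1}a_\ell x)\,dx ,
\]
where $\ell_0$ is the length of the primitive root of $\gamma$. By Weyl's
integration formula, the last integral multiplied by $c_*\sinh^2(\ell/2)$
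is the probability density $\pi_T(\ell)$ of the translation length of the
random product, for an absolute constant $c_*$. This density is continuous
in $(T,\ell)$, and
\[
  m(\gamma)=\frac{\ell_0}{\ell}\cdot\frac1{\omega(\ell)}
  \int_{T_0}^{T_1}\omega(T)\pi_T(\ell)\,dT .
\]
The integral is the density of the image of $\omega(T)\,dT$ under
$T\mapsto\ell$, averaged over the $\xi_i$. For fixed $\xi_i$ that map has
derivative $1+O(\rho)$ and moves points by at most $\Delta$. Since
$\log\omega$ has bounded derivative on $[1,\infty)$, the claims follow.
\end{proof}

\subsection{Comparison of crossing numbers}
Write $|i-k|$ for distance in $\mathbb Z/n$, and call $i,k$ \emph{far} if
$|i-k|>2J$. For $h\in G$ let $R_i(h)$ be the following event: the segment
of length $t$ issuing from $\tilde x_ih$ has a translate, by an element of
$\Gamma\setminus\{1\}$, that comes within distance $1$ of one of
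$\tilde\alpha_{i-2J},\dots,\tilde\alpha_{i+2J}$. In the stationary chain,
condition on the $\xi_k$ and apply Lemma~\ref{lem:loops} to the $O(Jt^2)$
pairs of points at integer times on these segments. By \eqref{eq:sizes},
\begin{equation}\label{eq:R}
  \PP(R_i(h))\le CJt^2g^{-3/4}\le g^{-2/3}\qquad\text{for every }h .
\end{equation}

Put $w^+(x,y)=w^-(x,y)=q^{H(x,y)}$ if $(x,y)$ is not marginal, and put
$w^+=1$, $w^-=0$ on marginal pairs. For $V\subset\mathbb Z/n$ define
\[
  W^+_V=\prod_{\{i,k\}\subset V\text{ far}}w^+(x_i,x_k),\qquad
  W^-_V=\prod_{\{i,k\}\subset V\text{ far}}w^-(x_i,x_k)
  \prod_{i\in V}\big(1-1_{R_i(1)}\big).
\]
We omit the subscript when $V=\mathbb Z/n$.

\begin{lemma}\label{lem:sandwich}
If the class $\gamma$ of a cycle is primitive, then
$W^-\le q^{\iota(\gamma)}\le W^+$.
\end{lemma}

\begin{proof}
Let $i,k$ be far, with $(x_i,x_k)$ not marginal. Deform $\alpha(x_i)$ and
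$\alpha(x_k)$ through geodesic segments into $\gamma_i$ and $\gamma_k$,
moving all points by $O(\rho)<\varepsilon/3$. No endpoint of one segment
ever meets the other, so no pair of lifts gains or loses its crossing.
Hence $\gamma_i$ and $\gamma_k$ cross exactly $H(x_i,x_k)$ times, and the
upper bound follows.

If $W^->0$, then no far pair is marginal and no $R_i(1)$ occurs. A
self-intersection of $\gamma$ involving $\gamma_i$ and $\gamma_k$ with
$|i-k|\le2J$ would force $R_i(1)$. So in this case
$W^-=q^{\iota(\gamma)}$.
\end{proof}

\section{Inserting the Constraints}\label{sec:insert}

\subsection{Heuristics}
If the $x_i$ were independent, segment $j+1$ would cross one of its $j$
predecessors with probability about $jp$. Multiplying the complementary
probabilities would give $e^{-n^2p/2}=e^{-\mu(T)}$. Two things stand in
the way. First, when $L$ is close to $g$ the chain runs into many other
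segments before it has mixed, so conditioning on their avoidance changes its
law substantially. Second, the conditioned segments might gather into
bundles that are easier to avoid.

Lemma~\ref{lem:obstacle} deals with both. The conditioning changes the
incoming and outgoing densities at a given step by only $O(\sigma)$ in
$L^2$. It therefore changes the chance of a crossing by $O(\sigma^2)$,
which is small compared with $np$, and it leaves each segment nearly
uniformly distributed relative to those far from it in time. We now make
this precise.

\subsection{Products of operators}

\begin{lemma}\label{lem:cone}
Let $v$ be a probability density with $v\le g^7$, and let $F_1,\dots,F_J$
be obstacle functions. Then $\psi=Q[1-F_1]\cdots Q[1-F_J]v$ satisfies
\[
  0\le\Pi\psi\le1,\qquad \nm{\psi-\Pi\psi}\le4\sigma\,\Pi\psi+g^{-6}.
\]
The same holds for the adjoint operators.
\end{lemma}

\begin{proof}
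The operators preserve positivity and do not increase integrals of
nonnegative functions. Let $f=m+e\ge0$, where $m=\Pi f$, and write
$(P-Q[F])f=m'+e'$ in the same way. By Lemma~\ref{lem:obstacle},
\[
  \nm{e'}\le\sigma m+(2\sqrt\sigma+2\varepsilon)\nm e,\qquad
  m'\ge(1-\sigma)m-\sigma\nm e .
\]
For small $\varepsilon_0$ the number
$\vartheta=2\sqrt\sigma+2\varepsilon+4\sigma^2$ is at most $\exp(-10)$, and
\[
  \nm{e'}-4\sigma m'\le\vartheta\nm e-2\sigma m
  \le\vartheta\,(\nm e-4\sigma m).
\]
Iterate, and note that $\vartheta^J\nm v\le g^{-10}g^{7/2}$. The bounds
used are unchanged on passing to adjoints.
\end{proof}

\subsection{The conditional law of one segment}
Fix one of the two signs and suppress it. Put $Z(V)=\int W_V\,dM$, and let
$\PP_V$ and $\EE_V$ refer to the measure $W_V\,dM/Z(V)$. If $F$ is a
function of $x_i$ and of the $x_k$ with $k$ far from $i$, let $\bar F$ be
its integral in $x_i$ against $\nu$. For $i\notin V$ an important example
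is
\[
  F_{V,i}=1-\prod_{k\in V\text{ far from }i}w(x_i,x_k),
\]
which is an obstacle function of $x_i$.

\begin{proposition}\label{prop:insert}
For every $V\subset\mathbb Z/n$ we have $Z(V)>0$, and the following hold.
\begin{enumerate}
\item[(a)] Let $E$ be an event determined by the $(x_k,\xi_k)$ with
$|k-i|\le6J$, for some $i$. If $E$ has probability at most $g^{-5/8}$ in
the stationary chain, then $\PP_V(E)\le g^{-3/5}$.
\item[(b)] Let $i\notin V$, and let $F$ be a $[0,1]$-valued function of
$x_i$ and of the $x_k$ with $k$ far from $i$. Then
\[
  |\EE_VF-\EE_V\bar F|\le C\sigma+Cg^{-3/5}.
\]
If $F$ is an obstacle function of $x_i$ for all values of the other
variables, then $\sigma$ may be replaced by $\sigma^2$.
\item[(c)] If $i\notin V$, then
\begin{equation}\label{eq:ratio}
  \frac{Z(V\cup\{i\})}{Z(V)}
  =1-\EE_V\bar F_{V,i}+O(\sigma^2+g^{-3/5})\ \ge\ 1-10^{-4}.
\end{equation}
\end{enumerate}
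\end{proposition}

\begin{proof}
We use induction on $|V|$, starting from $Z(\emptyset)=1+O(g^{-3})$. Only
the last inequality in \eqref{eq:ratio} is carried through the induction,
so the constants do not grow. Assume it for all smaller sets. Fix $i$ and
let $V'=\{k\in V:|k-i|>10J\}$. Then $Z(V)>0$, and
\begin{equation}\label{eq:delete}
  Z(V')\le(1-10^{-4})^{-(20J+1)}Z(V)\le g^{1/100}Z(V).
\end{equation}

(a) The weight $W_{V'}$ depends only on variables with $|k-i|>8J$. Given
these, by \eqref{eq:density}, the law of the variables with $|k-i|\le6J$
has density at most $2$ relative to the stationary chain. Therefore
\begin{equation}\label{eq:local}
  \int_EW_{V'}\,dM\le2g^{-5/8}Z(V')\le g^{-3/5}Z(V).
\end{equation}
As $W_V\le W_{V'}$, this proves (a).

(b) Let $\widetilde W$ be $W_V$ with the factors $1-1_{R_k(1)}$,
$|k-i|\le4J$, removed. The union of these $R_k(1)$ is an event of the kind
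in (a), by \eqref{eq:R}. Since $\widetilde W\le W_{V'}$, inequality
\eqref{eq:local} gives
\begin{equation}\label{eq:drop}
  0\le\int(\widetilde W-W_V)\,dM\le g^{-3/5}Z(V).
\end{equation}
Let $I=\{i-J,\dots,i+J\}$. Call $x_k$ \emph{exterior} if $k\notin I$, and
call $\xi_k$ exterior if $k,k+1\notin I$. No two indices of $I$ are far.
Hence, for fixed exterior variables,
\[
  \widetilde W=W_{\rm ext}\prod_{k\in I\setminus\{i\}}(1-F_k(x_k)),
\]
where $W_{\rm ext}\le W_{V'}$ depends only on the exterior variables and
each $F_k$ is an obstacle function, equal to zero if $k\notin V$. The
arguments of $F$ other than $x_i$ are exterior.

Integrate $F\prod_k(1-F_k)$ over the remaining variables, against the
$2J+2$ transition densities that involve them. The result is
$\ip{\varphi}{Q[F]\psi}$, where
\begin{align*}
  \varphi&=Q[1-F_{i-1}]^*\cdots Q[1-F_{i-J}]^*\,K(x_{i-J-1}a_t,\cdot),\\
  \psi&=Q[1-F_{i+1}]\cdots Q[1-F_{i+J}]\,K(\cdot,x_{i+J+1}).
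\end{align*}
Split $\varphi$ and $\psi$ into their means and mean-zero parts, and apply
Lemma~\ref{lem:cone}. With
$\sigma_F=\max(\nm{Q[F]1},\nm{Q[F]^*1})$ we find
\begin{align*}
  \ip{\varphi}{Q[F]\psi}
   &=\Pi\varphi\,\Pi\psi\,\big(\bar F+O(\sigma\sigma_F+\sigma^2)\big)
     +O(g^{-6}),\\
  \ip{\varphi}{P\psi}
   &=\Pi\varphi\,\Pi\psi\,\big(1+O(\sigma^2)\big)+O(g^{-6}).
\end{align*}
In the second line the mixed terms vanish because $P1=P^*1=1$. Thus
\begin{equation}\label{eq:window}
  \big|\ip{\varphi}{Q[F]\psi}-\bar F\ip{\varphi}{P\psi}\big|
  \le C(\sigma\sigma_F+\sigma^2)\ip{\varphi}{P\psi}+Cg^{-6}.
\end{equation}
Here $\sigma_F\le1$ always, and $\sigma_F\le\sigma$ for obstacle functions.

Multiply \eqref{eq:window} by $W_{\rm ext}$ and integrate over the exterior
variables. The unweighted integral over the window is at least $1/2$, by
\eqref{eq:density}, so the last term contributes at most $Cg^{-6}Z(V')$.
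We obtain
\[
  \Big|\int(F-\bar F)\widetilde W\,dM\Big|
  \le C(\sigma\sup\sigma_F+\sigma^2)\int\widetilde W\,dM+Cg^{-6}Z(V').
\]
With \eqref{eq:delete} and \eqref{eq:drop} this proves (b).

(c) The ratio in \eqref{eq:ratio} differs from $1-\EE_VF_{V,i}$ by at most
$\PP_V(R_i(1))$. So the equality follows from (a), (b) and \eqref{eq:R}.
Since $\bar F_{V,i}\le C\varepsilon t\le C\varepsilon^{19/20}$, the
inequality holds for small $\varepsilon_0$ and large $g_0$.
\end{proof}

\subsection{The segments do not bunch}

\begin{lemma}\label{lem:rate}
Let $i\notin V$. For the lower sign,
\[
  \EE_V\bar F_{V,i}\le(1-q)|V|p+C\varepsilon^2 .
\]
For the upper sign,
\[
  \EE_V\bar F_{V,i}\ge(1-q)(|V|-4J)\,p\,(1-C\varepsilon^{1/20}).
\]
\end{lemma}

\begin{proof}
The first bound follows from $1-\prod w\le\sum(1-w)$, the inequality
$1-q^H\le(1-q)H$, and Lemma~\ref{lem:crofton}.

For the second, let $B_k$ be the set of $y\in\Omega$ such that
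$H(x_k,y)=1$, the pair $(x_k,y)$ is not marginal, and $H(x_j,y)=0$ for all
$j\ne k$. These sets are disjoint, so
$\bar F_{V,i}\ge(1-q)\sum_k\nu(B_k)$, summed over the $k\in V$ far from
$i$. There are at least $|V|-4J$ such $k$. By \eqref{eq:crofton},
$\nu(B_k)$ is $p$ times the probability that $x_k\mathbf h\in B_k$. It
therefore suffices to show that $x_k\mathbf h\notin B_k$ with probability
$O(\varepsilon^{1/20})$, when the cycle has law $\PP_V$ and
$\mathbf h=a_sr_\theta a_{-s'}$ is independent of it.

Let $\beta\subset\HH$ be the segment of length $t$ issuing from
$\tilde x_k\mathbf h$. It crosses $\tilde\alpha_k$ once, at
$z=\tilde x_ka_so$. If $x_k\mathbf h\notin B_k$, one of four things
happens.

(i) $H(x_k,x_k\mathbf h)=1$ and the pair is marginal. By
Lemma~\ref{lem:crofton} this has probability at most
$C\varepsilon t/(gp)\le C\varepsilon$.

(ii) $\beta$ meets $\tilde\alpha_j$ at a point $z'$, where
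$0<|j-k|\le2J$. Suppose that $1\le s\le t-1$. Then $d(z,z')\ge1-O(\rho)$,
and both points are within $O(\rho)$ of the lifted closed geodesic. By
convexity so is the point of $[z,z']$ at distance $1/2$ from $z$, which is
therefore within $O(\rho)$ of $\tilde\alpha_k$. This forces
$|\sin\theta|=O(\rho)$. Hence (ii) has probability $O(1/t+\rho)$.

(iii) A nontrivial translate of $\beta$ meets some $\tilde\alpha_j$ with
$|j-k|\le2J$. Then $R_k(\mathbf h)$ occurs. By \eqref{eq:R} and
Proposition~\ref{prop:insert}(a), the probability is at most $g^{-3/5}$.

(iv) $H(x_j,x_k\mathbf h)\ge1$ for some $j$ far from $k$. Let $F$ be the
probability of this given the cycle. As $\nu$ is invariant under right
translations, \eqref{eq:crofton} shows that the integral of $F$ in $x_k$ is
at most $np$. Since $W_V\le W_{V\setminus\{k\}}$,
Proposition~\ref{prop:insert}(b),(c) gives
\[
  \EE_VF\le2\,\EE_{V\setminus\{k\}}F\le C(\varepsilon t+\sigma+g^{-3/5}).
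\]

By \eqref{eq:sizes} all four bounds are $O(\varepsilon^{1/20})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}
Put $\mathcal E=\varepsilon^{1/25}(1+\mu(L))$. Insert the indices one at a
time, and add the logarithms of the $n$ ratios \eqref{eq:ratio}. The
quadratic terms in the logarithms are $O(\sigma^2+g^{-3/5})$, because
$(\varepsilon t)^2\le\sigma^2$. The accumulated errors are bounded by
\[
  n\sigma^2\le CL\varepsilon\cdot\varepsilon^{1/20}\log^2(1/\varepsilon)
  \le C\mathcal E,\qquad
  ng^{-3/5}\le g^{-1/10}\frac{L}{\sqrt g}\le C\mathcal E .
\]
Also $\sum_{j<n}jp=\mu(T)(1-1/n)$ and $J/n\le\varepsilon^{1/5}$.
Lemma~\ref{lem:rate} therefore gives, uniformly for $T\in[L/2,2L]$,
\begin{equation}\label{eq:two}
  \int W^-\,dM_T\ge e^{-(1-q)\mu(T)-C\mathcal E},\qquad
  \int W^+\,dM_T\le e^{-(1-q)\mu(T)+C\mathcal E}.
\end{equation}

It remains to return to geodesics. There are at most $Cge^r$ primitive
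classes of length at most $r$ \cite[Theorem 4.1.6 and Lemma 6.6.4]{buser}.
An imprimitive class of length at most $L$ has a root of length at most
$L/2$, and its exponent is at most $CLg^{1/4}$. Since $L\ge g^{1/4}$ and
$\Delta\le L/10$, these imprimitive classes and the primitive classes of
length at most $L/2+\Delta$ number at most $e^{2L/3}$ in all.

Apply Lemmas~\ref{lem:mass} and~\ref{lem:sandwich}, first on
$[L/2,L-\Delta]$ and then on $[L/2,L+\Delta]$. Using \eqref{eq:two} and
$\Delta=O(\mathcal E)$, we obtain
\[
  c_*e^{-C\mathcal E}I_--e^{2L/3}\le N_q(L)
  \le c_*e^{C\mathcal E}I_++e^{2L/3},\qquad
  I_\pm=\int_{L/2}^{L\pm\Delta}\omega(T)e^{-(1-q)\mu(T)}\,dT .
\]
The integrand has logarithmic derivative $1+O(\varepsilon+1/L)$. Hence
$I_\pm=\omega(L)\exp\{-(1-q)\mu(L)+O(\mathcal E)\}$. For small
$\varepsilon_0$ the main terms exceed $e^{3L/4}$, so
\[
  N_q(L)=c_*\,\omega(L)\exp\{-(1-q)\mu(L)+O(\mathcal E)\}.
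\]
Dividing by the same formula for $q=1$ gives \eqref{eq:main}. \qed

\section{Random Surfaces, Limit Laws, and Arithmetic Surfaces}
\label{sec:appl}

\subsection{Proof of Theorem~\ref{thm:random}}
Mirzakhani \cite{mirz13} proved that, for an absolute $\delta>0$, the
probability of $\lambda_1\ge\delta$ tends to $1$. Let $D$ be the
corresponding constant of Theorem~\ref{thm:det}. By
\cite[Theorem 1.2]{LW}, there are subsets $\mathcal M_g'$ of moduli space,
of probability tending to $1$, such that
\[
  \EE\Big[\sum_\gamma F(\ell(\gamma))\ \Big|\ \mathcal M_g'\Big]
  \le C\int_0^\infty F(\ell)\,\frac{\sinh^2(\ell/2)}{\ell}\,d\ell
\]
for every $F\ge0$ supported in $[0,D\log g]$. The sum is over primitive
oriented closed geodesics. Thus the left side of \eqref{eq:short} has
conditional mean $O(\log g)$. By Markov's inequality \eqref{eq:short} holds
with probability tending to $1$, and Theorem~\ref{thm:det} applies. \qed

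\subsection{Proof of Corollary~\ref{cor:laws}}
The ratio $N_q(L)/N(L)$ is the generating function $\EE q^{\iota}$. In case
(a) it converges on $[0,1]$ to $\exp\{-(1-q)b^2/(4\pi^2)\}$, which proves
the Poisson limit.

In case (b) write $\mu=\mu(L)$. Then $\mu\to\infty$ and
$\mu^{-1}\log\EE q^\iota\to q-1$ for $0\le q\le1$. The choice $q=0$ settles
$a=0$. For $a>0$ the upper bound is Markov's inequality
$\PP\{\iota\le a\mu\}\le a^{-a\mu}\EE a^\iota$.

For the lower bound take $0<q<a$, and tilt the law of $\iota$ by
$q^\iota$. Under the tilted law, $\mu^{-1}\log\EE e^{s\iota}$ tends to
$q(e^s-1)$ for all $s$ near $0$. Hence $\iota/\mu\to q$ in probability.
Undoing the tilt gives
\[
  \PP\{\iota\le a\mu\}\ge\exp\{-(1-q+q\log q+o(1))\mu\}.
\]
Now let $q$ increase to $a$. \qed

\subsection{Congruence surfaces}
Theorem~\ref{thm:det} also applies to the surfaces of Buser and Sarnak
\cite{BS}. Fix positive integers $a,b$ for which the quaternion norm form
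$y_0^2-ay_1^2-by_2^2+aby_3^2$ is anisotropic over $\mathbb Q$. For a large
prime $m$, let $\Gamma(m)$ be the group of integral quaternions of norm $1$
congruent to $1$ modulo $m$. These are normal subgroups of a fixed
cocompact lattice, and $\Gamma(m)\backslash\HH$ has genus comparable to
$m^3$. Selberg's theorem and the Jacquet--Langlands correspondence give
$\lambda_1\ge3/16$; see \cite{bergeron}.

A nontrivial element of $\Gamma(m)$ has $y_0\equiv1\pmod{m^2}$ and
$y_0\ne1$. In particular the systole exceeds $1$. Among nontrivial elements
with all $|y_j|\le Y$ there are $O(Y/m^2)$ choices of $y_0$ and $O(Y/m)$
choices of $y_3$. For any $\tau>0$ the divisor bound leaves
$O_\tau(Y^{2\tau})$ choices of $(y_1,y_2)$. Taking $Y=Ce^{r/2}$ and using
normality, we see that each point of $\HH$ is displaced at most $r$ by only
$O_\tau(e^{(1+\tau)r}/g)$ nontrivial elements.

A primitive geodesic of length $\ell\le r$ contributes at least $\ell$ to
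the integral in \eqref{eq:orbitcount} with $R=r+1$. Hence
$\sum_{\ell(\gamma)\le r}\ell(\gamma)=O_\tau(e^{(1+\tau)r})$, and the left
side of \eqref{eq:short} is $O_\tau(g^{\tau D})$. With $\tau=1/(8D)$ this
proves \eqref{eq:short} for large $m$. So \eqref{eq:main} and
Corollary~\ref{cor:laws} hold along this family.

\end{document}
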